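# The hard edge of Wishart matrices with arbitrary source is universal under finite variance

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be an $(N+\alpha)\times N$ matrix with i.i.d. centred entries of variance one. We prove that the smallest eigenvalues of $B^{1/2}X^*AXB^{1/2}$ have asymptotically the same joint law as in the Gaussian case, uniformly over all positive definite $A$ and $B$. No moment beyond the second is assumed. This is new even for $A=B=I$. We parametrise all limit laws, and we compute the complex limits explicitly when one of $A,B$ has no spikes. This extends the hard edge theorem of Desrosiers and Forrester and answers their question about row-correlated matrices.

## 1. Introduction

Let $\mathbb F=\mathbb R$ or $\mathbb C$. Fix an $\mathbb F$-valued random variable $\xi$, with law $\mu$, such that
$$\mathbb E\xi=0,\qquad \mathbb E|\xi|^2=1,\qquad \text{and }\ \mathbb E\xi^2=0\ \text{ if }\mathbb F=\mathbb C .$$
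Fix an integer $\alpha\ge0$. Let $X$ be an $(N+\alpha)\times N$ matrix of independent copies of $\xi$. Let $A,B$ be deterministic positive definite matrices over $\mathbb F$, of sizes $N+\alpha$ and $N$. We study the eigenvalues $\lambda_1\le\lambda_2\le\cdots$ of
$$W=B^{1/2}X^*AXB^{1/2}.$$

### Previous results

**Gaussian entries.** Desrosiers and Forrester [DF] found the hard edge limit when $\mathbb F=\mathbb C$, $A=I$ and $B$ is a finite rank perturbation of $I$. In [DF, §7.2] they asked for the limit when $A$ is perturbed instead, for general $\alpha$. Ramírez and Rider [RR] described one-sided finite rank limits for $\beta=1,2,4$ by random operators. Hachem, Hardy and Najim [HHN] obtained the Bessel kernel for one-sided complex models whose covariance has spectrum bounded away from $0$ and $\infty$.

**General entries, $A=B=I$.** Tao and Vu [TV] proved universality assuming $\mathbb E|\xi|^{C_0}<\infty$ for a large constant $C_0$; the value $10^4$ suffices. Related theorems cover sparse matrices [CL] and Lévy matrices [Lo]. Under finite variance alone, the least singular value was known to have order $N^{-1/2}$ [RT, Tat]. To my knowledge, its limit law was not known.

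**General entries, one deterministic factor.** Letwin and Polavarapu [LP] proved a lower tail bound at the correct scale. Häggblom [H] found the asymptotics of the extreme lower tail for real symmetric subgaussian entries, at thresholds polynomially below the hard edge scale.

### New results

If $a_1\ge a_2\ge\cdots$ are the eigenvalues of $A^{-1}$, put
$$\tau_j(A)=\sum_{i\ge j}a_i,\qquad \rho_j(A)=a_j/\tau_j(A)\in(0,1].$$
Define $\tau_j(B)$ and $\rho_j(B)$ in the same way. Each eigenvalue has its own scale:
$$\Lambda_j=N^{-1}\,\tau_{j+\alpha}(A)\,\tau_j(B)\,\lambda_j .$$
We will see that $X$ has full rank with probability tending to one. Quantities that require full rank may be defined arbitrarily on the complementary event.

**Theorem 1.** *Fix $m\ge1$.*

*(a) The Prokhorov distance between the law of $(\log\lambda_1,\dots,\log\lambda_m)$ and its law for Gaussian entries tends to zero as $N\to\infty$, uniformly over all positive definite $A$ and $B$.*

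*(b) Suppose $\rho_j(A)\to\rho_j$ and $\rho_j(B)\to\rho_j'$ for every $j$. Then $(\Lambda_1,\dots,\Lambda_m)$ converges in law to a random vector in $(0,\infty)^m$. The limit law depends only on $\mathbb F,\alpha,(\rho_j),(\rho'_j)$.*

Every sequence $(A,B)$ has a subsequence satisfying the hypothesis of (b), so (b) accounts for all limits.

Take $A=B=I$ and $\alpha=0$. Edelman's Gaussian formulas [E] then give, under finite variance alone,
$$\mathbb P\big(N\sigma_{\min}(X)^2\le x\big)\longrightarrow\begin{cases}1-e^{-x/2-\sqrt x},&\mathbb F=\mathbb R,\\ 1-e^{-x},&\mathbb F=\mathbb C.\end{cases}$$

Call a sequence of positive definite matrices *flat* if its $\rho_1$ tends to zero.

**Theorem 2.** *Let $\mathbb F=\mathbb C$. Suppose one of $A,B$ is flat, and let $\tau$ be the trace of its inverse. Let $b_1\ge b_2\ge\cdots$ be the eigenvalues of the inverse of the other. Suppose that, for some $\kappa=\kappa_N>0$ and a fixed $j\ge0$,*
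$$\frac{b_i}\kappa\to\infty\ \ (i\le j),\qquad \frac{b_{j+i}}\kappa\to\omega_i\ \ (i\ge1),\qquad \sum_{i>j}\frac{b_i}\kappa\to\omega_0+\sum_{i\ge1}\omega_i\in(0,\infty).$$
*Put $\Phi(u)=e^{-\omega_0u}\prod_{i\ge1}(1-\omega_iu)$. Then the points $\kappa\tau\lambda_i/N$ converge in law, vaguely on $(0,\infty)$, to the determinantal process with kernel*
$$K(x,y)=\oint_{|z|=2R}\frac{dz}{2\pi i}\oint_{|w|=R}\frac{dw}{2\pi i}\,\frac{e^{-xz+yw}}{w-z}\Big(\frac zw\Big)^{\nu}\frac{\Phi(1/w)}{\Phi(1/z)},\qquad R>\omega_1 .$$
*Here $\nu=j+\alpha$ if the flat matrix is $A$, and $\nu=j-\alpha$ if it is $B$.*

The limit in [DF] is the case of Gaussian $\xi$, $A=I$, $\kappa=4N$ and $\Phi(u)=e^{-u/4}\prod_{i\le q}(1-h_iu)$. The case $B=I$ answers their open problem: *the row-correlated kernel is their kernel with $\alpha$ replaced by $-\alpha$.* For Gaussian entries this follows quickly from a known finite-$N$ formula. The main work of this paper is the universality. Unlike [DF] and [TV], we give no rate of convergence.

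The key step is a limit law for the inverse in arbitrary directions. Throughout, a *Gaussian matrix* has i.i.d. standard Gaussian entries in $\mathbb F$.

**Theorem 3.** *Let $\alpha=0$ and fix $k$. Then $X$ is invertible with probability tending to one. For any deterministic $N\times k$ matrices $Q,R$ with orthonormal columns,*
$$\sqrt N\,Q^*X^{-1}R\ \Longrightarrow\ G^{-1}G',$$
*where $G,G'$ are independent $k\times k$ Gaussian matrices.*

Since $Q,R$ may be arbitrary sequences, this convergence is uniform in $Q,R$.

### Method

We expose the rows one at a time, as in Girko's method of perpendiculars, and follow three approximate martingales. Finite variance gives a drift $o(1)$ on each of about $\log N$ dyadic scales, which is not enough. We therefore reorder the rows so that those with the smallest entries are exposed last. The total drift is then controlled by a tail of $\mathbb E|\xi|^2$.

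Conditioning on labels that record large entries is a familiar device; see [Ag]. The ideas of sampling the inverse and of applying a central limit theorem to the last few rows come from [TV]. We sample in Gaussian directions and in exterior powers, which gives uniformity in $A,B$.

The symbol $\|\cdot\|$ denotes the Euclidean or operator norm, and $\mathbf 1$ is the all-ones column vector. In Sections 2–4, $X$ is square, $N$ is large, and the constants $c,C>0$ depend only on $\mu$.

## 2. Reordering the rows, and delocalisation

### Labels

Let $h(u)=\inf\{t\ge0:\mathbb P(|\xi|^2>t)\le u\}$. This function is nonincreasing and $\int_0^1h=1$. Put
$$L=\lfloor\tfrac12\log_4N\rfloor,\qquad \gamma=\Big(\int_0^{L/N}h\Big)^{1/2}\to0,\qquad h_\ell=\max\{h(\gamma\ell/N),\sqrt N\}\quad(1\le\ell\le L).$$
By monotonicity, $N^{-1}\sum_\ell h_\ell\le\gamma+L/\sqrt N$ and $Lh_L\le\sum_\ell h_\ell$. Hence
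$$\frac1N\Big(\sum_{\ell=1}^Lh_\ell+h_L\log N\Big)\to0. \tag{1}$$

Let $E_\ell$ be the set of rows all of whose entries have squared modulus at most $h_\ell$. Then $\mu^{\otimes N}(E_\ell)\ge e^{-2\gamma\ell}$. Independently for each row $x$, assign the label $\ell\in\{1,\dots,L\}$ with conditional probability
$$4^{-\ell}\,1_{E_\ell}(x)/\mu^{\otimes N}(E_\ell)\le3^{-\ell},$$
and otherwise assign the label $0$. Given the labels, the rows are independent, with the following laws.

- A row with label $\ell\ge1$ has i.i.d. entries, distributed as $\xi$ conditioned on $|\xi|^2\le h_\ell$. By Cauchy–Schwarz their mean has modulus at most $2\sqrt{\gamma\ell/N}$. Their variance tends to $1$, uniformly in $\ell$.
- A row with label $0$ has law $f\mu^{\otimes N}$, where $\frac12\le f\le\frac32$ and $\int|f-1|\,d\mu^{\otimes N}\le C\gamma$.

By Chebyshev's inequality, with probability tending to one each label $\ell\ge1$ occurs between $\frac12N4^{-\ell}$ and $2N4^{-\ell}$ times. **Until the end of Section 4 we condition on such a labelling.** All estimates are uniform in the labelling.

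Number the rows $x_1,\dots,x_N$ so that their labels satisfy $\ell(1)\ge\ell(2)\ge\cdots$. In Theorem 3 this only permutes the rows of $R$. We have
$$\ell(d)=0\ \Rightarrow\ d>N/8,\qquad\quad 1\le\ell(d)<L\ \Rightarrow\ \tfrac18N4^{-\ell(d)}<d\le3N4^{-\ell(d)}. \tag{2}$$

Write $x_d=\sigma_d(y_d+\delta_d\mathbf 1^T)$. For positive labels, choose the scalars $\sigma_d>0$ and $\delta_d$ so that the entries of $y_d$ have mean zero and variance one. For label $0$, take $\sigma_d=1$ and $\delta_d=0$. Then
$$\max_d|\sigma_d-1|\to0,\qquad \sum_d|\delta_d|^2\to0,\qquad N\max_d|\delta_d|^2\le\log N. \tag{3}$$

### A small ball estimate

Choose $M$ so that the restriction $\mu_M$ of $\mu$ to $\{|\cdot|\le M\}$ has at least two points in its support.

**Lemma 4.** *There is $c_0\in(0,1)$ with the following property. Let $x$ have independent coordinates whose laws dominate $\frac13\mu_M$. For any deterministic vector $v$ and matrix $0\preceq H\preceq I$,*
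$$\mathbb P\big(\|H^{1/2}(x+v)\|^2\le2c_0\operatorname{tr}H\big)\le Ce^{-c\operatorname{tr}H}.$$

*Proof.* Write $x_i=\epsilon_iu_i+(1-\epsilon_i)u_i'$ with all variables independent. Here $\epsilon_i$ is Bernoulli with parameter $\frac13\mu_M(\mathbb F)$, and $u_i$ has law $\mu_M/\mu_M(\mathbb F)$. By Chernoff's bound, $\sum\epsilon_iH_{ii}\ge c\operatorname{tr}H$ except with probability $e^{-c\operatorname{tr}H}$.

Given $\epsilon$ and $u'$, the norm in the statement is a convex $1$-Lipschitz function of the bounded variables $u_i$. Its mean square is at least $\operatorname{Var}(u_1)\sum\epsilon_iH_{ii}$. By Talagrand's inequality [Tal], it deviates from its root mean square by more than $t$ with probability at most $Ce^{-ct^2}$. ∎

Since $f\le\frac32$ and $\sigma_d^2\le2$, every deterministic orthogonal projection $P$ of rank $d$ satisfies
$$\mathbb P(\|Py_d^*\|^2<c_0d)\le Ce^{-cd}. \tag{4}$$

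### Delocalisation

Fix a unit vector $r\in\mathbb F^N$. Let $Y_d$ be the matrix with rows $x_{d+1},\dots,x_N$, and put $r_{>d}=(r_{d+1},\dots,r_N)^T$. Let $P_d$ and $\hat P_d$ be the orthogonal projections onto the kernels of $Y_d$ and of $\hat Y_d=[\,Y_d,\ \sqrt N r_{>d}\,]$. Set
$$p_d=\max_{i\le N}(\hat P_d)_{ii},$$
which is nondecreasing in $d$.

When $Y_d$ has full row rank, let $z_d$ be the solution of $Y_dz=r_{>d}$ of least norm. The kernel of $\hat Y_d$ contains $\ker Y_d\times\{0\}$ and $(z_d,-N^{-1/2})$. Therefore
$$(P_d)_{ii}\le p_d,\qquad \|u\|_\infty^2\le p_d\|u\|^2\ \ (u\in\ker Y_d),\qquad \|z_d\|_\infty^2\le p_d\big(\|z_d\|^2+N^{-1}\big). \tag{5}$$
Put $\theta_d=h_{\ell(d)}p_d/d$ if $\ell(d)\ge1$, and $\theta_d=0$ otherwise.

**Lemma 5.** *$\max_d\theta_d+\sum_d\theta_d/d\to0$ in probability. In particular, $p_D\to0$ in probability for fixed $D$.*

*Proof.* Fix $K\ge1$, and let $d\in[K\log N,N/2]$ be a power of two. Put $\eta=d^2/N$ and $F=\operatorname{tr}\eta(Y_dY_d^*+\eta)^{-1}$.

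*A lower bound for $F$.* For $j>d$ let $H_j=\eta(Y_d^*Y_d-x_j^*x_j+\eta)^{-1}$. This matrix is independent of $x_j$. By interlacing, $d\le\operatorname{tr}H_j\le F+d+1$. Define
$$\Theta_d=1+\frac1{N-d}\sum_{j>d}\frac{x_jH_jx_j^*}{\operatorname{tr}H_j}.$$
By (3), $f\le\frac32$ and $d\ge\log N$, we have $\mathbb E\Theta_d\le C$. The Schur complement formula and Jensen's inequality give
$$F=\sum_{j>d}\frac{\eta}{\eta+x_jH_jx_j^*}\ge\frac{(N-d)\eta}{\eta+(\Theta_d-1)(F+d+1)}\ge\frac{d^2}{2\Theta_d(F+2d)}.$$
Considering the cases $F\le d$ and $F>d$, we get $F\ge d/(6\Theta_d)$.

*An upper bound for $p_d$.* For $i\le N$, let $\chi_i$ be column $i$ of $Y_d$, and let $H_i'=\eta(\hat Y_d\hat Y_d^*-\chi_i\chi_i^*+\eta)^{-1}$. Then $\operatorname{tr}H_i'\ge F-1$, and
$$(\hat P_d)_{ii}\le\big[\eta(\hat Y_d^*\hat Y_d+\eta)^{-1}\big]_{ii}=\frac\eta{\eta+\chi_i^*H_i'\chi_i}.$$
Given the other columns, $H_i'$ is fixed and $\chi_i$ satisfies the hypothesis of Lemma 4. For rows with label $0$ this uses $\frac12\le f\le\frac32$.

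Take a large constant $C_1$. Let $\mathcal E$ be the event that, for all the above $d$ and all $i$:

- $\Theta_d\le d/(C_1\log N)$;
- $\chi_i^*H_i'\chi_i\ge c_0\operatorname{tr}H_i'$ whenever $\operatorname{tr}H_i'\ge\frac1{12}C_1\log N$.

Markov's inequality and Lemma 4 give $\mathbb P(\mathcal E^c)\le C/K+o(1)$. On $\mathcal E$ we have $F\ge\frac16C_1\log N$, and so $p_d\le C\eta/F\le C\Theta_dd/N$. Since $p_d$ is monotone and at most $1$,
$$\mathbb E[p_d1_{\mathcal E}]\le C(d+K\log N)/N\qquad\text{for all }1\le d\le N .$$

*Summation.* By (2), each label $1\le\ell<L$ meets $O(1)$ dyadic blocks of indices, and there $d\ge\sqrt N/8$. The label $L$ meets $O(\log N)$ blocks. Hence
$$\mathbb E\Big[1_{\mathcal E}\sum_{j\ge0}\ \max_{2^j\le d<2^{j+1}}\theta_d\Big]\le\frac{CK}N\Big(\sum_{\ell<L}h_\ell+h_L\log N\Big),$$
which tends to zero by (1). The sum over $j$ dominates both $\max\theta_d$ and $\sum\theta_d/d$. Now let $K\to\infty$. ∎

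## 3. Exposing the rows

### One step

**Lemma 6.** *Let $y=y_d$. Let $P$ be a deterministic orthogonal projection of rank $d$ with all $P_{ii}\le p$. Let $u,v$ be deterministic vectors of norm at most $2$. Put*
$$T=\|Py^*\|^2/d-1,\qquad J=1/\max(1+T,c_0),\qquad \zeta=\overline{(yu)}\,(yv)\,J .$$
*The bound*
$$|\mathbb E\zeta-u^*v|+|\mathbb E[(yu)J]|^2+\mathbb E|J-1|^2\le C\varepsilon \tag{6}$$
*holds in each of the following cases.*

*(i) $\ell(d)=0$, and $\varepsilon=\varepsilon_N\to0$ is a suitable sequence independent of $d,P,u,v$. In this case the variables $\zeta$ are uniformly integrable.*

*(ii) $\ell(d)\ge1$, $\theta:=h_{\ell(d)}p/d\le1$, and $\varepsilon=d^{-1/2}+\theta$. If also $\|u\|_\infty^2,\|v\|_\infty^2\le4p$, then $\mathbb E|\zeta|^2\le Cd\varepsilon$.*

*Proof.* Write $T=T_1+T_2$, where
$$T_1=\frac1d\sum_iP_{ii}(|y_i|^2-1),\qquad T_2=\frac1d\sum_{i\ne j}P_{ij}y_i\bar y_j .$$
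For independent centred entries of variance one, $\mathbb E|T_2|^2\le2/d$.

(i) Work first under $\mu^{\otimes N}$. Split each entry into a bounded centred part and a centred part of small variance. This shows that the variables $|yu|^2$ are uniformly integrable. The weights $P_{ii}/d$ sum to $1$ and are at most $8/N$, so $T_1\to0$ in probability by the weak law of large numbers. Thus $J$ and $f$ are bounded and tend to $1$ in probability, uniformly. Inserting the density $f$ into the expectations proves (i).

(ii) Put $h=h_{\ell(d)}$. Then $|y_i|^2\le Ch$, so $\mathbb E|y_i|^4\le Ch$ and $\mathbb E|y_i|^6\le Ch^2$. We use $\sum_iP_{ii}^2\le pd$ and $\sum_j|P_{ij}|^2=P_{ii}$. Direct expansion gives
$$\mathbb ET_1^2\le C\theta,\qquad |\mathbb E\,\overline{(yu)}(yv)T_1|\le C\theta,\qquad |\mathbb E\,\overline{(yu)}(yv)T_2|\le C\|P\|_{HS}/d=Cd^{-1/2}.$$

We claim that also $\mathbb E|yu|^2T^2\le C\varepsilon$. For centred functions $\phi_1,\dots,\phi_s$ of an entry, orthogonality gives
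$$\mathbb E\Big|\sum_{i_1,\dots,i_s\text{ distinct}}a_{i_1\dots i_s}\prod_l\phi_l(y_{i_l})\Big|^2\le s!\,\sum|a_{i_1\dots i_s}|^2\prod_l\mathbb E|\phi_l|^2 .$$
Expand $(yu)T=\sum_ku_ky_kT$ and group the terms as follows.

- The terms of $(yu)T_1$ with $k=i$ have a sum with mean $O(\sqrt{hpd}/d)=O(\sqrt\theta)$ and variance $O(h^2p^2/d^2)=O(\theta^2)$.
- The terms of $(yu)T_1$ with $k\ne i$ have a sum with second moment $O(\theta)$.
- The terms of $(yu)T_2$ with $k\notin\{i,j\}$ have a sum with second moment $O(1/d)$.
- The terms of $(yu)T_2$ with $k=i$ sum to $d^{-1}\sum_{i\ne j}u_iP_{ij}y_i^2\bar y_j$. Split $y_i^2$ into its mean and its centred part. The two resulting sums have second moments $O(1/d)$ and $O(hp/d^2)$. The case $k=j$ is the same.

This proves the claim. Since $|J-1|\le C|T|$ and $|J-1+T|\le CT^2$, the bound (6) follows. Finally, $\mathbb E|yu|^4\le C(1+h\|u\|_\infty^2)\le C(1+d\theta)$, and likewise for $v$. This gives the bound on $\mathbb E|\zeta|^2$. ∎

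### All but the last $D$ steps

We now let $N\to\infty$ first and then $D\to\infty$. We write $o_*(1)$ for a quantity that tends to zero in probability in this iterated limit. An event is *likely* if its probability tends to one in this limit.

**Proposition 7.** *It is likely that $Y_D$ has full row rank. For deterministic unit vectors $q,r$,*
$$\frac ND\|P_Dq\|^2=1+o_*(1),\qquad D\|z_D\|^2=\|r_{>D}\|^2+o_*(1),\qquad \sqrt N\,q^*z_D=o_*(1).$$

*Proof.* Put $q_0=\mathbf 1/\sqrt N$, and define
$$\mathsf a_d(q)=\frac Nd\|P_dq\|^2,\qquad \mathsf b_d=(d+1)\|z_d\|^2,\qquad \mathsf c_d(q)=\sqrt N\,q^*z_d .$$
At $d=N$ these equal $1,0,0$. We expose $x_d$ for $d=N,N-1,\dots,D+1$. A quantity at step $d$ is *predictable* if it is a function of $Y_d$.

*Stopping.* By Lemma 5 there is a deterministic sequence $\eta_N\to0$ such that $\max\theta_d+\sum\theta_d/d\le\eta_N$ with probability tending to one. Call step $d$ *active* if all earlier steps are active, $Y_d$ has full row rank, and
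$$\mathsf a_d(q),\ \mathsf a_d(q_0),\ \mathsf b_d\le2,\qquad |\mathsf c_d(q_0)|\le1,\qquad \theta_d+\sum_{j\ge d}\theta_j/j\le\eta_N .$$
Activity is predictable. At an active step we may apply Lemma 6 conditionally on $Y_d$, with $P=P_d$ and $p=p_d$. Write $J_d,\zeta_d,\varepsilon_d$ for the quantities in that lemma. Over the active steps,
$$\max_d\varepsilon_d+\sum_d\varepsilon_d/d\le CD^{-1/2}+o(1). \tag{7}$$

*A martingale estimate.* Put $w_d=4(|r_d|+|\delta_d|)$, so that $\sum w_d^2\le C$. Suppose that at active steps we are given predictable vectors $u_d,v_d$ and scalars $s_d,t_d$ with
$$\|u_d\|,\|v_d\|\le2,\qquad \|u_d\|_\infty^2,\|v_d\|_\infty^2\le4p_d,\qquad |s_d|,|t_d|\le w_d. \tag{8}$$
At active steps set
$$\Delta_d=\frac1d\Big[\overline{(y_du_d+\sqrt d\,s_d)}\,(y_dv_d+\sqrt d\,t_d)\,J_d-u_d^*v_d\Big]-\bar s_dt_d,$$
and at other steps set $\Delta_d=0$. We claim that
$$\max_{j>D}\Big|\sum_{d\ge j}\Delta_d\Big|=o_*(1). \tag{9}$$
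To prove this, split $\Delta_d$ into three parts.

1. The first part is $(\zeta_d-u_d^*v_d)/d$. Its conditional means have total modulus at most $C\sum\varepsilon_d/d$. For positive labels, its conditional variances sum to at most $C\sum\varepsilon_d/d$, and Doob's inequality applies. For label $0$ we have $1/d\le8/N$. Truncate $\zeta_d$ at a large constant, apply Doob's inequality to the bounded part, and bound the rest in $L^1$ by uniform integrability.
2. The second part is $d^{-1/2}J_d(\bar s_d\,y_dv_d+t_d\,\overline{y_du_d})$. Its conditional variances sum to at most $C/D$. Its conditional means have total modulus at most $C\sum w_d\sqrt{\varepsilon_d/d}\le C(\sum\varepsilon_d/d)^{1/2}$.
3. The third part is $\bar s_dt_d(J_d-1)$. Its conditional absolute first moments sum to at most $C\max\sqrt{\varepsilon_d}$.

Together with (7), these bounds prove (9).

Next put $\tilde x_d=x_d/\sigma_d$, $\tilde r_d=r_d/\sigma_d$ and $S_d=\|P_d\tilde x_d^*\|^2/d$. By (4), it is likely that $\|P_dy_d^*\|^2\ge c_0d$ at every active step. At an active step, $\|P_d\mathbf 1\|^2=d\,\mathsf a_d(q_0)\le2d$. So on this likely event,
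$$S_d>0\qquad\text{and}\qquad|S_d^{-1}-J_d|\le C|\delta_d|.$$
On this event, replacing $J_d$ by $S_d^{-1}$ changes the $\Delta_d$ by a total expected amount at most $C\max|\delta_d|\sum(d^{-1}+w_d^2)$. This tends to zero by (3). Thus (9) remains true after the replacement, which we make from now on.

*The recursions.* When $S_d>0$, the matrix $Y_{d-1}$ has full row rank, and
$$P_{d-1}=P_d-\frac{P_d\tilde x_d^*\tilde x_dP_d}{dS_d},\qquad z_{d-1}=z_d+\frac{P_d\tilde x_d^*\,(\tilde r_d-\tilde x_dz_d)}{dS_d}.$$
Also $P_dz_d=0$. Substitution shows that each increment in the table equals $\Delta_d+\bar s_dt_d$ exactly.

| Increment | $u_d$ | $s_d$ | $v_d$ | $t_d$ |
|---|---|---|---|---|
| $\mathsf a_d(q)-\mathsf a_{d-1}(q)$ | $\sqrt{N/(d-1)}\,P_dq$ | $\delta_d\mathbf 1^Tu_d/\sqrt d$ | $u_d$ | $s_d$ |
| $\mathsf b_{d-1}-\mathsf b_d$ | $-\sqrt d\,z_d$ | $\tilde r_d-\delta_d\mathbf 1^Tz_d$ | $u_d$ | $s_d$ |
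| $\mathsf c_{d-1}(q)-\mathsf c_d(q)$ | $\sqrt{N/d}\,P_dq$ | $\delta_d\mathbf 1^Tu_d/\sqrt d$ | $-\sqrt d\,z_d$ | $\tilde r_d-\delta_d\mathbf 1^Tz_d$ |

At active steps, $\|P_d\mathbf 1\|^2\le2d$ and $|\mathbf 1^Tz_d|=|\mathsf c_d(q_0)|\le1$. Together with (5), these bounds give (8). They also give $|s_d|\le3|\delta_d|$ in the first and third lines, and $|t_d-\tilde r_d|\le|\delta_d|$ in the second and third.

Apply (9) and (3), both for $q$ and for $q_0$. Uniformly over active steps $d$, and for $q'\in\{q,q_0\}$,
$$\mathsf a_{d-1}(q')=1+o_*(1),\qquad \mathsf b_{d-1}=\sum_{j\ge d}|r_j|^2+o_*(1),\qquad \mathsf c_{d-1}(q')=o_*(1).$$
On a likely event, therefore, each active step forces the next one to be active. On that event all steps are active, and $d=D+1$ gives the proposition. ∎

## 4. Proof of Theorem 3

### The Gaussian case

If $X$ is Gaussian, then
$$Q^*X^{-1}\overset d=G^{-1}U^*,\qquad U=\Xi(\Xi^*\Xi)^{-1/2}, \tag{10}$$
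where $G$ and $\Xi$ are independent Gaussian matrices of sizes $k\times k$ and $N\times k$.

To see this, assume by invariance that $Q$ consists of the first $k$ coordinate vectors. Let $U$ be a uniformly random orthonormal basis of the orthogonal complement of the last $N-k$ columns of $X$. Then $U$ is Haar distributed, and $U^*X=[G,0]$ with $G$ Gaussian and independent of $U$. This proves (10). Since $\Xi^*\Xi/N\to I$, Theorem 3 follows for Gaussian $X$.

### The general case

Let $X'$ consist of the rows $x_1,\dots,x_D$. For large $N$ these all have label $L$. Let $V$ be an $N\times D$ orthonormal basis of $\ker Y_D$, chosen as a function of $Y_D$. Let $Z$ be the least norm solution of $Y_DZ=R_{>D}$, so that $V^*Z=0$. Put
$$F=\sqrt{N/D}\;V^*Q,\qquad E=R_{\le D}-X'Z .$$
If $Y_D$ has full row rank and $X'V$ is invertible, then $X$ is invertible and
$$\sqrt N\,Q^*X^{-1}R=\sqrt N\,Q^*Z+F^*\sqrt D\,(X'V)^{-1}E. \tag{11}$$

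Proposition 7 and polarisation give
$$F^*F=I+o_*(1),\qquad DZ^*Z=R_{>D}^*R_{>D}+o_*(1),\qquad \sqrt N\,Q^*Z=o_*(1).$$
They also give $\mathbf 1^TZ=o_*(1)$ and $\|\mathbf 1^TV\|^2=D(1+o_*(1))$. By (3), we may therefore replace each $x_d$ by $y_d$ in $X'V$ and $X'Z$. On a likely event, the error tends to zero in probability as $N\to\infty$ with $D$ fixed.

*The matrix $E$ is nearly an isometry.* Condition on $Y_D$. The variables $\|\sqrt D\,y_dZ\|^2$ are uniformly integrable, by the splitting used in Lemma 6(i). The weak law of large numbers gives
$$\sum_{d\le D}(y_dZ)^*(y_dZ)=DZ^*Z+o_*(1).$$
The cross terms in $E^*E$ are centred, with variance $O(\|Z\|^2)=O(1/D)$. Hence $E^*E=I+o_*(1)$.

*The matrix $X'V$ is asymptotically an independent Gaussian matrix.* Fix $D$, and let $y$ be one of $y_1,\dots,y_D$. Put $\beta=\dim_{\mathbb R}\mathbb F$. Let $u\perp w$ be deterministic vectors of bounded norm with $\|u\|_\infty\to0$. We claim that
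$$\mathbb E\,e^{i\operatorname{Re}y(u+w)}=e^{-\|u\|^2/(2\beta)}\,\mathbb E\,e^{i\operatorname{Re}yw}+o(1). \tag{12}$$
Indeed, let $I=\{i:|w_i|^2>\|u\|_\infty\}$. Then $\|u_I\|^2\le\|w\|^2\|u\|_\infty\to0$, so $u_I$ may be discarded. Outside $I$ all coefficients tend to zero uniformly, so Lindeberg's theorem applies to both $(u+w)_{I^c}$ and $w_{I^c}$. Since $\|(u+w)_{I^c}\|^2=\|u\|^2+\|w_{I^c}\|^2+o(1)$, (12) follows.

By Lemma 5 and (5), we may apply (12) conditionally on $Y_D$, with $u$ in the range of $V$ and $w$ in the range of $Z$. The rows $y_1,\dots,y_D$ are independent. So as $N\to\infty$, we may replace $X'V$ in the joint law of $(X'V,E,F)$ by a $D\times D$ Gaussian matrix $G_D$ independent of $(E,F)$. In particular, it is likely that $X'V$ is invertible.

Finally, take polar decompositions of $E$ and $F$, and use the two-sided unitary invariance of $G_D$. In law,
$$F^*\sqrt D\,G_D^{-1}E=(I+o_*(1))\,\big[\sqrt D\,G_D^{-1}\big]_{k\times k}\,(I+o_*(1)),$$
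where $[\cdot]_{k\times k}$ is the upper left corner. By the Gaussian case, this corner converges in law to $G^{-1}G'$ as $D\to\infty$. The left side of (11) does not depend on $D$, so it converges in law to $G^{-1}G'$. Averaging over the labels completes the proof. ∎

## 5. Proof of Theorem 1

We use two standard facts about a nonzero nonnegative polynomial $\psi$ in independent Gaussian variables:
$$\mathbb E\psi^2\le C(\mathbb E\psi)^2,\qquad \mathbb P(\psi\le t\,\mathbb E\psi)\le Ct^c. \tag{13}$$
The constants depend only on the degree. The first bound is hypercontractivity, and the second is the Carbery–Wright inequality [CW].

Write $\wedge^jM$ for the matrix of $j\times j$ minors of $M$. If $g$ is the wedge product of $j$ independent standard Gaussian vectors, then $\mathbb Egg^*=j!\,I$.

Put $\pi_j(A)=\tau_1(A)\cdots\tau_j(A)$. Let $e_j$ be the $j$th elementary symmetric polynomial in the eigenvalues $a_i$ of $A^{-1}$. Then
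$$e_j\le\pi_j(A)\le j!\,e_j. \tag{14}$$
The first inequality holds because $i_1<\dots<i_j$ forces $i_l\ge l$. For the second, write $j!\,e_j$ as a sum over distinct indices, and note that omitting any $l-1$ of the $a_i$ leaves a sum of at least $\tau_l$.

**Lemma 8.** *Fix $k$, and let $\Gamma$ be a Gaussian matrix with $k$ columns. Put*
$$\mathcal C_j(A)=\wedge^j(\Gamma^*A^{-1}\Gamma)/\pi_j(A),\qquad j\le k .$$
*The diagonal entries of these matrices are tight in $(0,\infty)$. If $\rho_i(A)\to\rho_i$ for all $i$, the matrices converge jointly in law. The limit depends on the sequence $A$ only through $(\rho_i)$.*

*Proof.* Each diagonal entry has mean $j!\,e_j/\pi_j\in[1,j!]$, so tightness follows from (13).

We may assume $A$ is diagonal. Let $g_i\in\mathbb F^k$ be the columns of $\Gamma^*$. Then
$$\mathcal C_j=\sum_{|I|=j}\frac{a_I}{\pi_j}\,g_Ig_I^*,\qquad a_I=\prod_{i\in I}a_i,\qquad g_I=\bigwedge_{i\in I}g_i .$$
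Fix $J\ge2k$, and put $v_i=\sum_{I\ni i}a_I/\pi_j$. By (14), $\sum_iv_i\le j$, and $v_i\le a_i/\tau_j\le2/J$ for $i>J$. By the Efron–Stein inequality, the mean square distance between $\mathcal C_j$ and $\mathbb E[\mathcal C_j\mid g_1,\dots,g_J]$ is $O_k(\sum_{i>J}v_i^2)=O_k(1/J)$.

This conditional expectation is a linear combination of fixed matrix polynomials in $(g_i)_{i\in I}$, over sets $I\subset\{1,\dots,J\}$ of size $l\le j$. The coefficients are
$$a_I\,e_{j-l}(a_{J+1},a_{J+2},\dots)/\pi_j .$$
Replace $e_{j-l}(a_{J+1},\dots)$ by $\tau_{J+1}^{j-l}/(j-l)!$. The difference is zero if $j-l\le1$, and is $O_k(a_{J+1}\tau_{J+1}^{j-l-1})$ otherwise. By (14), the total change in the coefficients is $O_k(a_{J+1}/\tau_j)=O_k(1/J)$.

Each new coefficient is a constant times a product of ratios of the form
$$\tau_i/\tau_s=\prod_{s\le t<i}(1-\rho_t(A))\qquad\text{or}\qquad a_i/\tau_s=\rho_i(A)\,\tau_i/\tau_s,\qquad s\le i .$$
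So it is a fixed polynomial in $\rho_1(A),\dots,\rho_J(A)$, and it converges. Let $N\to\infty$ and then $J\to\infty$. ∎

### Part (b) for square matrices

Let $\alpha=0$, and put
$$M=\sqrt N\,B^{-1/2}X^{-1}A^{-1/2},\qquad \Pi_j=\pi_j(A)\pi_j(B).$$
Since $MM^*=NW^{-1}$,
$$\mathcal N_j:=\|\wedge^jM\|^2/\Pi_j=(\Lambda_1\cdots\Lambda_j)^{-1}.$$
It suffices to show that $(\mathcal N_1,\dots,\mathcal N_m)$ has a limit law on $(0,\infty)^m$ that depends only on $\mathbb F,\rho,\rho'$.

**Step 1: Gaussian samples of $M$ converge.** Let $\Gamma,\Gamma'$ be $N\times k$ Gaussian matrices, independent of each other and of $X$. Take polar decompositions
$$B^{-1/2}\Gamma=Q\,(\Gamma^*B^{-1}\Gamma)^{1/2},\qquad A^{-1/2}\Gamma'=R\,(\Gamma'^*A^{-1}\Gamma')^{1/2}.$$
Form $\mathcal C_j(B)$ from $\Gamma$ and $\mathcal C_j(A)$ from $\Gamma'$. Then
$$\Pi_j^{-1/2}\wedge^j(\Gamma^*M\Gamma')=\mathcal C_j(B)^{1/2}\,\wedge^j\!\big(\sqrt N\,Q^*X^{-1}R\big)\,\mathcal C_j(A)^{1/2}. \tag{15}$$
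Apply Theorem 3 conditionally on $\Gamma,\Gamma'$, and then Lemma 8. For each $k$, the matrices (15) with $j\le k$ converge jointly in law. The limit depends only on $\mathbb F,k,\rho,\rho'$.

**Step 2: tightness.** For $k=j$,
$$\mathbb E\big[\,|\det(\Gamma^*M\Gamma')|^2\mid X\big]=(j!)^2\|\wedge^jM\|_{HS}^2 .$$
By Step 1 and the second bound in (13), the variables $\mathcal H_j:=\|\wedge^jM\|^2_{HS}/\Pi_j$ are tight.

**Step 3: the samples determine the norms.** Put $(k)_j=j!\binom kj$, and let $K$ be a deterministic linear map on $\wedge^j\mathbb F^N$. We have
$$(K\wedge^j\Gamma)(K\wedge^j\Gamma)^*=\sum_{|I|=j}(Kg_I)(Kg_I)^*,$$
where $g_I$ is now the wedge product of the columns of $\Gamma$ indexed by $I$. Each term has mean $j!\,KK^*$. By (13), its mean square Hilbert–Schmidt norm is $O_j(\|K\|_{HS}^4)$. Terms with disjoint index sets are independent, and the proportion of intersecting pairs is $O_j(1/k)$. Therefore
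$$\mathbb E\Big|\frac{\|K\wedge^j\Gamma\|^2}{(k)_j}-\|K\|^2\Big|\le\frac{C_j}{\sqrt k}\|K\|_{HS}^2,\qquad \mathbb E\|K\wedge^j\Gamma\|_{HS}^2=(k)_j\|K\|^2_{HS}.$$
Applying this on each side of $\wedge^jM$ gives
$$\mathbb E\bigg[\,\Big|\frac{\|\wedge^j(\Gamma^*M\Gamma')\|^2}{(k)_j^2\,\Pi_j}-\mathcal N_j\Big|\ \bigg|\ X\bigg]\le\frac{2C_j}{\sqrt k}\,\mathcal H_j .$$
Let $N\to\infty$ and then $k\to\infty$. By Steps 1 and 2, the laws of $(\mathcal N_j)_{j\le m}$ form a Cauchy sequence in the Prokhorov metric. Their limit, a law on $[0,\infty)^m$, depends only on $\mathbb F,\rho,\rho'$.

**Step 4: the limit is strictly positive.** By Step 3 we may assume that $X$ is Gaussian. Take $k=2j$, $I=\{1,\dots,j\}$ and $I'=\{j+1,\dots,2j\}$. Let $\psi$ be the $(I,I')$ minor of $\Gamma^*MM^*\Gamma$, divided by $\Pi_j$. Then
$$\mathbb E\big[|\psi|^2\mid X\big]=(j!)^2\,\Pi_j^{-2}\operatorname{tr}\big[(\wedge^j(MM^*))^2\big]\le(j!)^2\,\mathcal N_j\mathcal H_j .$$
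So it suffices to show that $|\psi|$ is bounded away from zero in probability.

By (10), $\psi$ has the law of
$$u^*(\wedge^jF)^*\,K\,(\wedge^jF)\,v,\qquad F=(G^*)^{-1},\qquad K=\wedge^j(NU^*A^{-1}U)/\pi_j(A). \tag{16}$$
Here $u,v$ are columns $I,I'$ of $\mathcal C_j(B)^{1/2}$, and $F$ is independent of $(u,v,K)$. By Lemma 8 and $\Xi^*\Xi/N\to I$, the variables $\|u\|$, $\|v\|$ and $\operatorname{tr}K$ are tight in $(0,\infty)$. In any subsequential limit, therefore, $u,v\ne0$ and $0\ne K\succeq0$.

For such $u,v,K$, the expression (16) is a nonzero polynomial in the real coordinates of $F$. To see this, choose $I_0$ with $K_{I_0I_0}>0$. Let $V_0$ be the $2j\times j$ matrix of the coordinate vectors indexed by $I_0$. For $F=V_0L_0^*$ and $l=\wedge^jL_0$, the expression equals $K_{I_0I_0}\,\overline{l^*u}\;l^*v$. This is nonzero for a generic $2j\times j$ matrix $L_0$, because wedge products span $\wedge^j\mathbb F^{2j}$.

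Since $F$ has a density, every subsequential limit of $\psi$ is almost surely nonzero. This proves (b) for $\alpha=0$.

### Part (b) for $\alpha>0$

Add $\alpha$ independent columns to $X$ to make it square, and put $\tilde B=B\oplus\varepsilon I_\alpha$. Let $\tilde\lambda_i$ be the eigenvalues of the resulting square model. For fixed $N$, as $\varepsilon\to0$ we have $\tilde\lambda_{j+\alpha}\to\lambda_j$, and $\rho_i(\tilde B)\to1/(\alpha-i+1)$ for $i\le\alpha$. For small $\varepsilon$ we also have
$$\tau_{j+\alpha}(\tilde B)=\tau_j(B),\qquad\rho_{j+\alpha}(\tilde B)=\rho_j(B).$$
Choose $\varepsilon=\varepsilon_N$ so small that the limits of $\rho_i(\tilde B)$ hold as $N\to\infty$, and that $\tilde\lambda_{j+\alpha}/\lambda_j\to1$ in probability for $j\le m$. Now apply the square case with $m+\alpha$ eigenvalues.

### Part (a)

Suppose the distance stays above a positive constant along some sequence $(A,B)$. Pass to a subsequence along which all $\rho_j(A)$ and $\rho_j(B)$ converge. By (b), $(\log\Lambda_j)_{j\le m}$ has the same limit law for $\xi$ as for Gaussian entries. It differs from $(\log\lambda_j)_{j\le m}$ by a deterministic translation, which preserves the Prokhorov distance. This is a contradiction. ∎

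## 6. Proof of Theorem 2

We use the following formula of Baik, Ben Arous and Péché [BBP], extended to all dimensions by Onatski [O]; see also [HHN, §4]. Let $Y$ be a $p\times s$ complex Gaussian matrix, and let $\Sigma$ be positive definite, with $\Sigma^{-1}$ having eigenvalues $b_1,\dots,b_p$. Then the $\min(p,s)$ nonzero eigenvalues of $\Sigma^{1/2}YY^*\Sigma^{1/2}$ form a determinantal process with kernel
$$\oint\frac{dz}{2\pi i}\oint\frac{dw}{2\pi i}\,\frac{e^{-xz+yw}}{w-z}\Big(\frac zw\Big)^s\prod_{i=1}^p\frac{w-b_i}{z-b_i}. \tag{17}$$
The contours are disjoint. The $z$-contour encloses the $b_i$, and the $w$-contour encloses $0$. They may be nested, since the residue at $z=w$ is entire in $w$.

**The one-sided Gaussian case.** Suppose first that $X$ is Gaussian and the flat matrix is $I$, so that $\tau/N\to1$. Rescale so that $\kappa=1$. Formula (17) applies with $s-p=\alpha$ if $A=I$, and with $s-p=-\alpha$ if $B=I$. Put $\Phi_N(u)=\prod_{i>j}(1-b_iu)$. The last two factors in (17) equal
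$$\Big(\frac zw\Big)^\nu\,\frac{\Phi_N(1/w)}{\Phi_N(1/z)}\,\prod_{i\le j}\frac{w-b_i}{z-b_i}.$$
Since $\sum_{i>j+J}b_i^2=O(1/J)$, we have $\Phi_N\to\Phi$ locally uniformly.

Take $|w|=R$. Let the $z$-contour consist of the circle $|z|=2R$ and the boundary of the union of the unit discs centred at $b_1,\dots,b_j$. On the circle, the last product tends to $1$ uniformly. On the other part, $|w-b_i|/|z-b_i|\le C|z|$, so the integrand is $O(|z|^Ce^{-x\operatorname{Re}z})$, and this tends to zero.

The kernel therefore converges to $K$ locally uniformly on $(0,\infty)^2$, and on $[0,\infty)^2$ if $j=0$. By Hadamard's inequality the Fredholm expansions of the Laplace functionals converge. Hence the point processes converge.

The number of points in $(0,x]$ is also tight for each $x$. For $j=0$ its mean is bounded. In general, delete the $j$ coordinates corresponding to $b_1,\dots,b_j$. This reduces to the case $j=0$, and by interlacing it changes the count by at most $j$.

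**The general case.** A flat sequence satisfies $\rho_i\to0$ and $\tau_i/\tau\to1$ for each $i$, exactly as the identity does. For the other matrix, pass to a subsequence along which all $\rho_i$ converge and all $\kappa/\tau_i$ converge in $[0,\infty]$.

By Theorem 1(b), for every $m$ the vector $(\kappa\tau\lambda_i/N)_{i\le m}$ has the same limit law in $[0,\infty]^m$ as in the one-sided Gaussian model. By tightness of the Gaussian counts, for any fixed $x$ the $m$th point exceeds $x$ with limiting probability tending to one as $m\to\infty$. This then holds in both models, so the two point processes have the same vague limit. That limit does not depend on the subsequence. ∎
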